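\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbf}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Inj}{InjRad}

\title{Sublinear Criteria for Lattices: Unipotent Orbits and Injectivity Radius}
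\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a centre-free semisimple Lie group of real rank at least two, without compact factors. I prove two sublinear criteria for a discrete subgroup of $G$ to be a lattice. First, an irreducible Zariski-dense discrete subgroup is a lattice if and only if it sublinearly covers a \emph{single} orbit of a maximal unipotent subgroup. In infinite covolume, every horosphere therefore makes excursions of linear depth. It also follows that the covering group in Grayevsky's sublinear rigidity theorem is either cocompact or commensurable with the lattice it covers. Second, if $\La$ has infinite index in an arithmetic lattice of $\Q$-rank at least two, such as $\SL_3(\Z)$, then its locally symmetric space contains an embedded ball of radius $r$ within distance $Cr$ of the base point. This rate is optimal.
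\end{abstract}

\maketitle

\section{Introduction}

In high rank, rather little information about a discrete subgroup can force it to be a lattice. Three theorems of this kind form the background of this paper. Throughout, $G$ is a connected centre-free semisimple real Lie group without compact factors, $X=G/K$ is its symmetric space with base point $x_0$, and $|x|:=d(x,x_0)$. \emph{High rank} means real rank at least $2$. A discrete subgroup is \emph{irreducible} if it meets every proper normal subgroup of $G$ trivially, which is automatic when $G$ is simple. A \emph{horospherical} subgroup is the unipotent radical of a proper parabolic subgroup.

The first theorem was conjectured by Margulis, proved in many cases by Oh~\cite{Oh}, and in general by Benoist and Miquel.

\begin{thm}[Theorem 2.16 and Lemma 4.3 in~\cite{BM}]\label{thm:BM}
Let $G$ be of high rank. An irreducible Zariski-dense discrete subgroup of $G$ that contains a lattice of a horospherical subgroup is a non-uniform arithmetic lattice.
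\end{thm}

The second has a metric hypothesis. Say that $\La\leq G$ \emph{sublinearly covers} a set $Y\subset X$ if $d(y,\La x_0)/|y|\to0$ as $y\to\infty$ in $Y$.

\begin{thm}[Grayevsky~\cite{Gr}]\label{thm:Gr}
Let $\G\leq G$ be an irreducible lattice. An irreducible discrete subgroup that sublinearly covers $\G x_0$ is a lattice, and it is uniform if $\G$ is.
\end{thm}

The third concerns the injectivity radius $\Inj_\La(x):=\frac12\inf\{d(x,\la x)\mid 1\neq\la\in\La\}$. Its qualitative part is another conjecture of Margulis.

\begin{thm}[Fraczyk--Gelander~\cite{FG}; Gekhtman--Machado--Solan--Yifrach~\cite{GMSY1,GMSY2}]\label{thm:FG}
Let $G$ be simple of high rank and $\La\leq G$ discrete of infinite covolume. Then $\Inj_\La$ is unbounded. Moreover, there is $c>0$ such that its maximum on $B(x_0,R)$ is at least $c\log\log\log\log R$ for large $R$.
\end{thm}

Grayevsky proves Theorem~\ref{thm:Gr} by different arguments for different kinds of lattices, the hard case being $\Q$-rank $1$. He asks whether his geometric method extends to every $\Q$-rank, whether Theorem~\ref{thm:BM} has a geometric counterpart, and whether a group can cover a lattice sublinearly without covering it boundedly. He also asks how $\Inj_\La(x)$ is related to $|x|$. These questions are the subject of this paper.

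\subsection{Main Results}

The first result removes the lattice from the hypothesis of Theorem~\ref{thm:Gr}. One unipotent orbit is enough.

\begin{theoremintro}[Unipotent Orbit Criterion]\label{thm:main}
Let $G$ be of high rank, $\La\leq G$ an irreducible Zariski-dense discrete subgroup, $N\leq G$ a maximal unipotent subgroup and $x\in X$. The following are equivalent:
\begin{enumerate}
\item $\La$ sublinearly covers $Nx$.
\item $Nx$ lies in a bounded neighbourhood of $\La x_0$.
\item $\La$ is a uniform lattice, or $\La$ is a non-uniform arithmetic lattice and $N$ lies in one of its minimal rational parabolic subgroups.
\end{enumerate}
\end{theoremintro}

By the arithmeticity theorem every irreducible lattice satisfies (3) for some $N$, so this is a characterization of lattices, uniform and non-uniform alike. In contrast with Theorem~\ref{thm:BM}, the hypothesis does not provide a single unipotent element of $\La$. Theorem~\ref{thm:main} rests on the following dichotomy, which holds in every rank.

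\begin{theoremintro}\label{thm:dichotomy}
Let $\La\leq G$ be an irreducible Zariski-dense discrete subgroup that sublinearly covers an orbit of a maximal unipotent subgroup. Then either $\La$ is cocompact or it contains a lattice of a horospherical subgroup.
\end{theoremintro}

The second main result gives the exact order of growth in Theorem~\ref{thm:FG} for subgroups of $\SL_n(\Z)$ with $n\geq3$, of $\mathrm{Sp}_{2n}(\Z)$ with $n\geq2$, and of all other arithmetic lattices of high $\Q$-rank.

\begin{theoremintro}[Linear Growth of the Injectivity Radius]\label{thm:inj}
Let $\G\leq G$ be an irreducible arithmetic lattice of $\Q$-rank at least $2$. There is $C=C(\G,x_0)$ such that for every subgroup $\La\leq\G$ of infinite index and every $r\geq1$ there is $x\in X$ with
$$|x|\leq Cr\qquad\text{and}\qquad\Inj_\La(x)\geq r.$$
In particular, a subgroup of $\G$ whose injectivity radius grows sublinearly has finite index.
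\end{theoremintro}

For $\La\ne\{1\}$ the function $\Inj_\La$ is $1$-Lipschitz, so no faster rate is possible.

\subsubsection{Consequences}
Every horosphere contains an orbit of a maximal unipotent subgroup. This leads to a criterion phrased in terms of the metric alone.

\begin{corollaryintro}\label{cor:horosphere}
Let $G$ and $\La$ be as in Theorem~\ref{thm:main}. Unless $\La$ is a uniform lattice or a lattice of $\Q$-rank $1$, every horosphere $\mathcal H\subset X$ satisfies
$$\limsup_{y\in\mathcal H,\ y\to\infty}\frac{d(y,\La x_0)}{|y|}>0.$$
\end{corollaryintro}

One can also identify the lattice produced by Theorem~\ref{thm:Gr}. In~\cite{Gr}, commensurability is obtained in $\Q$-rank $1$, assuming that $\La$ covers $\G$ boundedly and that $\G$ covers $\La$ sublinearly.

\begin{corollaryintro}[Commensurability]\label{cor:comm}
Let $G$ be of high rank and $\G\leq G$ an irreducible lattice. An irreducible discrete subgroup that sublinearly covers $\G x_0$ is either cocompact or commensurable with $\G$. In both cases it covers $\G x_0$ boundedly.
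\end{corollaryintro}

\subsection{About the Proof}

\subsubsection{Unipotent Orbits}
Suppose $\La$ is not cocompact. As in~\cite{Gr}, the starting point is a horoball that misses $\La x_0$. At first this horoball has no relation to $N$. The proof of Theorem~\ref{thm:dichotomy} has three steps, and uses neither property (T) nor ergodic theory.

\begin{enumerate}
\item \emph{Moving the horoball} (Section~\ref{sec:horoball}). By Zariski density, a geodesic passing near an orbit point can be redirected into a translate of the empty horoball. If there were orbit points high above $Nx_0$, this would produce points of $Nx_0$ far from the orbit. Hence some $N$-invariant horoball, based at a point $\xi$, is empty up to a sublinear error.

\item \emph{A gap} (Section~\ref{sec:gap}). A horoball based very close to $\xi$, but not at $\xi$, is entered deeply by $Nx_0$. It follows that those elements of $\La$ which nearly identify two points of $N$ fix $\xi$ exactly. This is a coarse relative of Shimizu's lemma.

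\item \emph{Descent} (Section~\ref{sec:descent}). The image of $N$ in the quotient of $G$ by $\mathrm{Stab}_\La(\xi)$ now grows subexponentially. Either the unipotent radical contains a lattice, or the same situation recurs in a smaller parabolic subgroup.
\end{enumerate}

\subsubsection{Injectivity Radius}
If all conjugates of $\La$ in a large ball contain short elements, then one short element lies in many of them. Recurrence along unipotent subgroups, followed by commutators, produces unipotent elements. I take this idea from the work of Glasner and Lederle~\cite{GL} on recurrent subgroups of Chevalley groups, where it is used qualitatively. Here each step has a polynomial cost and only finitely many steps are needed. A polynomial bound on norms is a linear bound on distances.

\subsection{Possible Improvements, Related and Future Work}

Theorem~\ref{thm:main} fails without Zariski density, as a lattice of $N$ shows. It fails in $\R$-rank $1$, as a surface with a cusp and a funnel shows. Its proof uses Theorem~\ref{thm:BM} and does not give a new proof of that theorem. I do not know whether the implication from (1) to finite covolume holds for non-maximal horospherical subgroups.

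The qualitative form of Theorem~\ref{thm:inj} holds in every irreducible high rank lattice, by Bader, Gelander and Levit~\cite{BGL}. I do not obtain linear growth for arbitrary discrete subgroups, or for subgroups of lattices of $\Q$-rank less than $2$. The question in~\cite{Gr} on sublinear biLipschitz equivalence in the presence of $\R$-rank $1$ factors is not treated here.

\subsection{Organization of Paper}
Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:parabolic} carries out steps (1) and (2). Section~\ref{sec:lattice} carries out step (3), and deduces Theorems~\ref{thm:main} and~\ref{thm:dichotomy} and their corollaries. Section~\ref{sec:inj} proves Theorem~\ref{thm:inj}, and is independent of Sections~\ref{sec:parabolic} and~\ref{sec:lattice}.

\section{Preliminaries}\label{sec:prelim}

Identify $G$ with its adjoint image, and give $\mf g$ the inner product defined by the Cartan involution. Write $|g|:=|gx_0|$. It is comparable to $\log\|g\|$, where $\|g\|$ is the operator norm. Flag manifolds carry $K$-invariant Riemannian metrics, on which $g$ acts as an $e^{C|g|}$-Lipschitz map. The letters $c,C$ denote positive constants that may change from line to line. For background see~\cite{Eb,Rag,Bo}.

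\subsection{Parabolic Subgroups and Busemann Functions}\label{sec:notation}

Fix an Iwasawa decomposition $G=NAK$, and put $N_t:=\{u\in N\mid |u|\leq t\}$. A parabolic subgroup is \emph{standard} if it contains $NA$. A unit vector $H$ in the closed positive chamber of $\mf a$ determines:
\begin{itemize}
\item the group $a_t:=\exp(tH)$ and the endpoint $\xi:=\lim_{t\to+\infty}a_tx_0$;
\item the standard parabolic subgroup $Q:=\mathrm{Stab}_G(\xi)=UL$, where $U$ is the unipotent radical and $L$ is the centralizer of $H$, together with the opposite radical $U^-$;
\item the Busemann function $b$ at $\xi$, given by $b(nax_0)=-\langle H,\log a\rangle$.
\end{itemize}
Every proper standard parabolic subgroup arises in this way. The function $b$ is $N$-invariant, and $b\circ q-b$ is constant for $q\in Q$. The space $Lx_0$ is the Riemannian product of the line $a_\R x_0$ with another factor. The maps $nax_0\mapsto\log a$ and $ulx_0\mapsto lx_0$ are $1$-Lipschitz. A bar denotes the projections $Q\to L$ and $\mf q\to\mf l$. Note that $a_{-t}qa_t\to\bar q$ as $t\to+\infty$.

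\begin{lem}\label{lem:opposite}
For $g\in U^-$ one has $b(gx_0)\geq c|g|-C$.
\end{lem}

\begin{proof}
For a simple root $\beta$ with $\beta(H)>0$, let $e_\beta$ be a unit vector in the top exterior power of the nilradical of the corresponding maximal standard parabolic. Its weight is a positive multiple of the fundamental weight of $\beta$. Hence $b(gx_0)=\sum_\beta c_\beta\log\|g^{-1}e_\beta\|$ with all $c_\beta>0$. For $g\in U^-$ the component of $g^{-1}e_\beta$ along $e_\beta$ equals $1$, so each summand is non-negative. The tuple $(e_\beta)$ has trivial stabilizer in $U^-$, and orbits of unipotent groups are closed. Therefore the entries of $g$ are polynomials in the vectors $g^{-1}e_\beta$, which gives the bound.
\end{proof}

\begin{lem}\label{lem:centralizer}
If $Q$ contains no simple factor of $G$, then the centralizer of $U$ lies in $U$.
\end{lem}

\begin{proof}
An element $q$ centralizing $U$ lies in its normalizer $Q$. Then $\bar q$ acts trivially on $\mf u/[\mf u,\mf u]$, hence on an $L$-invariant complement of $[\mf u,\mf u]$ in $\mf u$, hence on $\mf u$. By duality it acts trivially on $\mf u^-$. These two algebras generate $\mf g$, so $\bar q=1$.
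\end{proof}

\begin{lem}\label{lem:align}
Let $R$ be conjugate to a standard parabolic subgroup $R_0$. For every $s\geq C$ there are $u\in N_s$ and $k\in K$ with $\|k-1\|\leq e^{-cs}$ and $(uk)^{-1}R(uk)=R_0$. The constants depend only on $G$.
\end{lem}

\begin{proof}
View $R$ and $R_0$ as points $y,y_0$ of $G/R_0$. The closure of every $N$-orbit contains $y_0$, so every $N$-orbit meets the open cell $N^-y_0$. By compactness there is a finite subset of $N$ that moves any given point into a fixed compact subset of this cell. Let $H_0$ be a fixed regular unit vector in the positive chamber and $a:=\exp(sH_0/3)$. Choose $n$ in the finite subset for the point $a^{-1}y$. Then $ana^{-1}y$ is $Ce^{-cs}$-close to $y_0$. Take $u:=an^{-1}a^{-1}$, and $k\in K$ closest to $1$ with $ky_0=u^{-1}y$.
\end{proof}

\subsection{Discrete Subgroups}\label{sec:discrete}

I use the following classical results.
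\begin{itemize}
\item \emph{Zassenhaus, Kazhdan--Margulis} (Theorem 8.16 in~\cite{Rag} and its proof). There is $\rho_0>0$ such that for every discrete $\Delta\leq G$, the vectors $Z\in\mf g$ with $\|Z\|<\rho_0$ and $\exp Z\in\Delta$ generate a nilpotent Lie algebra.
\item \emph{Malcev} (Chapter II in~\cite{Rag}). A discrete subgroup of a connected unipotent group $W$ is a lattice if and only if it is Zariski-dense in $W$. In that case its logarithms span a lattice of the vector space $\mf w$. Otherwise it lies in the kernel of a non-trivial continuous homomorphism $W\to\R$.
\item \emph{Borel--Tits}~\cite{BT}. In a connected reductive group over a field of characteristic zero, every unipotent subgroup lies in the unipotent radical of a parabolic subgroup that contains its normalizer and is defined over the same field.
\end{itemize}

For a discrete $\Delta\leq Q$ and $\rho\leq\rho_0$, let $\mf w_\Delta(\rho)$ be the Lie algebra generated by
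$$\{Z\in\mf q\mid \|\bar Z\|<\rho,\ \exp Z\in\Delta\}.$$
It is nilpotent, because $\Ad(a_{-t})$ moves any finitely many of these vectors into the ball of radius $\rho_0$. Shrink $\rho_0$ so that $\exp$ is a diffeomorphism on that ball. The same conjugation then shows that every $q\in Q$ with $\bar q=\exp Z_0$, $Z_0\in\mf l$ and $\|Z_0\|<\rho_0$ is of the form $\exp Z$ with $Z\in\mf q$ and $\bar Z=Z_0$.

Fix a left-invariant Riemannian metric on $G$, and let $\cO_\rho$ be the ball of radius $\rho$ about $1$.

\begin{defn}
For a discrete $\Delta\leq G$ and a bounded $E\subset G$, the \emph{covering number} $\cov_\Delta(E)$ is the least number of unit balls needed to cover the image of $E$ in $\Delta\backslash G$.
\end{defn}

For $0<\rho\leq1$, the set $E$ splits into at most $C\rho^{-\dim G}\cov_\Delta(E)$ subsets whose images have diameter less than $\rho$. I call them \emph{$\rho$-classes}. If $u,u'$ lie in the same $\rho$-class, then
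\begin{equation}\label{eq:class}
u'hu^{-1}\in\Delta\quad\text{for some }h\in\cO_\rho.
\end{equation}

\section{From One Orbit to a Parabolic Subgroup}\label{sec:parabolic}

In this section $\La$ is a Zariski-dense discrete subgroup that sublinearly covers $Nx_0$. Put $D(x):=d(x,\La x_0)$, and fix a non-decreasing sublinear function $\phi$ with
$$D(ux_0)\leq\phi(|u|)\qquad(u\in N).$$

\begin{defn}
A point $\eta\in X(\infty)$ is an \emph{exit} of $\La$ if a Busemann function at $\eta$ is bounded below on $\La x_0$.
\end{defn}

A discrete subgroup that is not cocompact has an exit. Indeed, take $y_n$ with $D(y_n)\to\infty$, translate by $\La$ so that $D(y_n)=|y_n|$, and let $\eta$ be a limit point of the $y_n$.

Fix an exit $\eta$. Choose the unit vector $H$ in the closed positive chamber for which $\eta$ lies in the $G$-orbit of $\lim_{t\to-\infty}a_tx_0$. I call the objects $H,\xi,b,Q$ of Section~\ref{sec:notation} the data \emph{opposite} to $\eta$. The goal of this section is:

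\begin{prop}\label{prop:parabolic}
With this notation, $\cov_{\La\cap Q}(N_t)=e^{o(t)}$.
\end{prop}

\paragraph{\textbf{Argument and Use of Sublinearity.}}
The hypothesis is used twice. It gives a sublinear lower bound for $b$ on $\La x_0$, and it transfers this bound to the translates $\la Nx_0$. Both times a sublinear error is compared with a linear rate of penetration into a horoball.

\subsection{An Almost Empty Horoball}\label{sec:horoball}

\begin{lem}\label{lem:lines}
There is $C$ such that for every $\la\in\La$ there is a unit speed geodesic $\sigma:\R\to X$ with
$$\sigma(+\infty)=\xi,\qquad d\big(\sigma(0),\la x_0\big)\leq C,\qquad D\big(\sigma(-t)\big)\geq t-C\quad(t\geq0).$$
\end{lem}

\begin{proof}
The pairs of endpoints of the translates of $a_\R x_0$ form an open $G$-orbit in $G\xi\times G\eta$. For each $\xi'\in G\xi$, the points paired with $\xi'$ form a non-empty Zariski-open subset of the flag manifold $G\eta$. By Zariski density this subset contains some $\eta'\in\La\eta$. All points of $G\xi$ near $\xi'$ are then joined to $\eta'$ by geodesics through a fixed bounded set.

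Since $G\xi$ is compact, there are finitely many exits $\eta_1,\dots,\eta_m$ such that every $\xi'\in G\xi$ is the forward endpoint of a geodesic $\sigma'$ with $\sigma'(-\infty)=\eta_i$ for some $i$ and $|\sigma'(0)|\leq C$. A Busemann function at $\eta_i$ is $1$-Lipschitz and bounded below on $\La x_0$, and it decreases at unit speed along $t\mapsto\sigma'(-t)$. So $D(\sigma'(-t))\geq t-C$. Apply this to $\xi'=\la^{-1}\xi$ and put $\sigma:=\la\sigma'$.
\end{proof}

\begin{lem}\label{lem:empty}
There is a non-decreasing sublinear function $\psi$ with $b(\la x_0)\geq-\psi(|\la|)$ for all $\la\in\La$.
\end{lem}

\begin{proof}
Let $t\geq0$ and $s:=D(a_tx_0)\leq t$. Apply Lemma~\ref{lem:lines} at an orbit point closest to $a_tx_0$, and write $\sigma(0)=nax_0$ with $n\in N$, $a\in A$. Since $na$ fixes $\xi$, one has $\sigma(\tau)=naa_\tau x_0$ for all $\tau$. Therefore
$$d\big(\sigma(-t),nx_0\big)=\|\log a-tH\|\leq d\big(\sigma(0),a_tx_0\big)\leq s+C.$$
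In particular $|n|\leq4t+2C$, and $t-C\leq D(\sigma(-t))\leq s+C+\phi(4t+2C)$. This proves
\begin{equation}\label{eq:ray}
D(a_tx_0)\geq t-o(t).
\end{equation}

Now let $\la\in\La$ and $r:=|\la|\geq1$. Write $\la x_0=uy$ with $u\in U$ and $y\in Lx_0$. Then $|y|\leq r$, $|u|\leq2r$ and $b(y)=b(\la x_0)$. Let $t=Mr$, where $M\geq2$ is a constant large enough that $|a_{-t}ua_t|\leq1$. The product structure of $Lx_0$ gives
$$D(a_tx_0)\leq d(uy,a_tx_0)\leq d(y,a_tx_0)+1\leq\sqrt{\big(t+b(y)\big)^2+r^2}+1\leq t+b(\la x_0)+\frac rM+1.$$
Comparing with~\eqref{eq:ray} shows that $\liminf_{|\la|\to\infty}b(\la x_0)/|\la|\geq-1/M$. As $M$ is arbitrarily large, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:parabolic}}\label{sec:gap}

\begin{lem}\label{lem:penetration}
Let $g\in G\setminus Q$, and let $\varepsilon>0$ be the distance from $g^{-1}\xi$ to $\xi$ in $G\xi$. There is $n\in N$ with
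$$|n|\geq c\log(1/\varepsilon)-C\qquad\text{and}\qquad b(gnx_0)\leq b(gx_0)-c|n|+C.$$
\end{lem}

\begin{proof}
By the Bruhat decomposition, $g^{-1}=nwq$, where $q\in Q$, the element $w\in K$ represents a Weyl group element with $w\xi\neq\xi$, and $n\in N\cap wU^-w^{-1}$. The element $n^{-1}$ takes the pair $(g^{-1}\xi,\xi)$ to $(w\xi,\xi)$, so $e^{C|n|}\varepsilon\geq c$. Since $q$ changes $b$ by a constant,
$$b(gx_0)-b(gnx_0)=b(w^{-1}n^{-1}wx_0),$$
and this is at least $c|n|-C$ by Lemma~\ref{lem:opposite}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parabolic}]
For $u\in N_t$ choose $\la_u\in\La$ such that $k_u:=u^{-1}\la_u$ satisfies $|k_u|\leq\phi(t)$. Given $u,u'\in N_t$, put $g:=k_{u'}k_u^{-1}$. Then $|g|\leq2\phi(t)$ and
\begin{equation}\label{eq:g}
u'gu^{-1}=\la_{u'}\la_u^{-1}\in\La.
\end{equation}
Suppose $g\notin Q$, and let $n$ be given by Lemma~\ref{lem:penetration}. By~\eqref{eq:g}, the point $y:=u'gnx_0$ is a $\La$-translate of $unx_0$. Hence $D(y)\leq\phi(t+|n|)$, while $|y|\leq t+2\phi(t)+|n|$. Lemma~\ref{lem:empty} and the $N$-invariance of $b$ yield
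$$-D(y)-\psi\big(|y|+D(y)\big)\leq b(y)=b(gnx_0)\leq2\phi(t)-c|n|+C.$$
The left-hand side is at least $-o(t+|n|)$. So $|n|=o(t)$, uniformly in $u$ and $u'$, and the distance from $g^{-1}\xi$ to $\xi$ is at least $e^{-o(t)}$.

Thus there is a function $\rho(t)=e^{-o(t)}\leq1$ such that $k_{u'}k_u^{-1}\in\cO_{\rho(t)}$ implies $k_{u'}k_u^{-1}\in Q$. Divide the set $\{k\in G\mid|k|\leq\phi(t)\}$ into $e^{o(t)}$ pieces, so that $k'k^{-1}\in\cO_{\rho(t)}$ whenever $k,k'$ lie in one piece. If $k_u$ and $k_{u'}$ lie in one piece, then the element~\eqref{eq:g} belongs to $\La\cap Q$, and $u,u'$ are at distance less than $1$ in $(\La\cap Q)\backslash G$.
\end{proof}

\section{A Horospherical Lattice}\label{sec:lattice}

This section converts the covering estimate into algebraic information.

\begin{prop}\label{prop:lattice}
Let $Q=UL$ be a standard parabolic subgroup containing no simple factor of $G$, and let $\Delta\leq Q$ be discrete with $\cov_\Delta(N_t)=e^{o(t)}$. Then:
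\begin{enumerate}
\item $\Delta$ normalizes a connected unipotent group $W\supset U$ in which $\Delta\cap W$ is a lattice.
\item $\Delta$ contains a lattice of a horospherical subgroup.
\end{enumerate}
\end{prop}

The second item needs its own argument, since $U$ may be irrational in $W$, and $W$ is not known to be horospherical.

\subsection{A Unipotent Lattice}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}(1)]
The nilpotent algebras $\mf w_\Delta(\rho)$ decrease as $\rho\to0$, so they equal a fixed algebra $\mf w$ for all small $\rho$. It is normalized by $\Delta$. I first show that $\mf u\subset\mf w$.

Let $B$ be a compact identity neighbourhood in $U$, and $B_t:=a_tBa_{-t}\subset N_{2t+C}$. The set $B_t$ contains a $1$-separated set of at least $c\vol(B_t)$ points. For a fixed small $\rho$, at least $e^{-o(t)}\vol(B_t)$ of them lie in one $\rho$-class. Fix one such point $u$ and let $u'$ vary. Then~\eqref{eq:class} gives at least $e^{-o(t)}\vol(B_t)$ distinct elements
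$$\delta=u'hu^{-1}\in\Delta,\qquad h\in Q\cap\cO_\rho.$$
Write $\delta=u_\delta\bar\delta$ with $u_\delta\in U$. The elements $\bar\delta=\bar h$ are close to $1$, and the $a_{-t}\delta a_t$ are bounded. So $u_\delta\in a_tB'a_{-t}$ for a fixed compact $B'\subset U$. As $\Delta$ is discrete, a unit ball of $U$ contains $u_\delta$ for only boundedly many $\delta$.

Suppose $V:=\exp(\mf w\cap\mf u)$ is a proper subgroup of $U$, and let $\chi:U\to\R$ be a non-trivial continuous homomorphism vanishing on $V$. Each $\delta$ is of the form $\exp Z$ with $Z\in\mf w$ and $\bar Z$ bounded. Since $\mf w\cap\mf u$ is an ideal of $\mf w$, the elements $\delta$ lie in the product of $V$ with a fixed compact subset of $Q$. Hence $|\chi(u_\delta)|\leq C$. The linear form $d\chi\circ\Ad(a_t)$ has norm at least $ce^{ct}$, so the unit neighbourhood in $U$ of $\{v\in a_tB'a_{-t}\mid|\chi(v)|\leq C\}$ has volume at most $Ce^{-ct}\vol(B_t)$. For large $t$ this contradicts the count above. Thus $\mf u\subset\mf w$.

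The semisimple part of any $Z\in\mf w$ centralizes the nilpotent algebra $\mf w$, so it vanishes by Lemma~\ref{lem:centralizer}. Therefore $W:=\exp\mf w$ is unipotent. The algebra $\mf w$ is generated by logarithms of elements of $\Delta\cap W$, so this group is Zariski-dense in $W$ and is a lattice in it.
\end{proof}

\begin{lem}\label{lem:unipotent}
Every $\delta\in\Delta$ whose eigenvalues are all sufficiently close to $1$ is unipotent.
\end{lem}

\begin{proof}
The element $\delta$ preserves a lattice of $\mf w$. Its characteristic polynomial on $\mf w$ therefore has integer coefficients, and must be a power of $(z-1)$. The semisimple part of $\delta$ centralizes $\mf w\supset\mf u$, and is trivial by Lemma~\ref{lem:centralizer}.
\end{proof}

\subsection{Descent Through Parabolic Subgroups}\label{sec:descent}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}(2)]
Call a proper standard parabolic subgroup \emph{admissible} if it contains groups $\Delta_n$, each $G$-conjugate to a subgroup of $\Delta$, such that
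$$\cov_{\Delta_n}(N_{t_n})=e^{o(t_n)}\quad\text{for some sequence }t_n\to\infty.$$
The group $Q$ is admissible. Let $Q'=U'L'$ be admissible of least dimension. I show that $\Delta_n\cap U'$ is a lattice in $U'$ for some $n$.

Write $t=t_n$ and $m:=\dim G$. Bars now refer to $Q'$. Let $\mf v_n(\rho)$ be the image of $\mf w_{\Delta_n}(\rho)$ in $\mf l'$. An element of $Q'$ has the same eigenvalues as its projection. By Lemma~\ref{lem:unipotent}, for small $\rho$ the nilpotent algebra $\mf v_n(\rho)$ is generated by nilpotent elements, so it is the Lie algebra of a unipotent group.

Fix $c_0>0$ such that, for large $t$, $\exp Y\in N_t$ whenever $Y\in\mf n$ and $\|Y\|\leq e^{c_0t}$. Put $\kappa:=c_0/(2m)$. After passing to a subsequence, one of two cases holds for all $n$.

\paragraph{\textbf{Case 1: $\mf v_n(e^{-\kappa t})=0$.}}
Suppose $\Delta_n\cap U'$ is not a lattice in $U'$. Then it lies in the kernel of a homomorphism $\chi:U'\to\R$ with $\|d\chi\|=1$. Choose a unit vector $Y\in\mf u'$ with $d\chi(Y)=1$. Put $\rho:=ce^{-\kappa t}$ for a small constant $c$. The set $N_t$ has at most $e^{c_0t/2+o(t)}$ $\rho$-classes. For large $n$, two of the points $\exp(jY)$, with $j$ an integer in $[0,e^{c_0t}]$, lie in the same class. This gives
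$$\delta=\exp(j'Y)\,h\exp(-jY)\in\Delta_n,\qquad j\neq j',\quad h\in Q'\cap\cO_\rho.$$
As $\bar\delta=\bar h$, the assumption of this case forces $\bar\delta=1$. So $\delta$ and $h$ lie in $U'$, and $0=\chi(\delta)=j'-j+O(\rho)$, which is absurd. Hence $\Delta_n\cap U'$ is a lattice for large $n$.

\paragraph{\textbf{Case 2: $\mf v_n(e^{-\kappa t})\neq0$.}}
Put $\rho_j:=e^{-j\kappa t/(m+1)}$ for $1\leq j\leq m+1$. The algebras $\mf v_n(\rho_j)$ are nested and non-zero, so $\mf v_n(\rho_j)=\mf v_n(\rho_{j+1})=:\mf v$ for some $j$. If $\delta\in\Delta_n$ and $\|\bar\delta\|\leq\rho_j/\rho_{j+1}$, then $\Ad(\bar\delta)$ maps $\mf v_n(\rho_{j+1})$ into $\mf v_n(\rho_j)$, and therefore normalizes $\mf v$. By the Borel--Tits theorem in $L'$, there is a parabolic subgroup $R_n\subsetneq Q'$ of $G$ containing all $\delta\in\Delta_n$ with $|\delta|\leq5s$. Here $s:=c_1t$, with $0<c_1<1/2$ independent of $n$.

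Put $\Delta_n':=\Delta_n\cap R_n$. For two points of $N_{2s}$ in the same $1$-class, the element~\eqref{eq:class} has length at most $4s+C$, so it lies in $\Delta_n'$. Hence $\cov_{\Delta_n'}(N_{2s})=e^{o(t)}$.

Pass to a subsequence along which the $R_n$ are conjugate to one standard $R_0$. Take $u\in N_s$ and $k\in K$ from Lemma~\ref{lem:align}, and put $\Delta_n'':=(uk)^{-1}\Delta_n'(uk)\leq R_0$. If $c_2>0$ is small enough, then for every $v\in N_{c_2s}$
$$ukv=uv\,(v^{-1}kv)\in N_{2s}\,\cO_1.$$
Left translation by $uk$ is an isometry from $\Delta_n''\backslash G$ to $\Delta_n'\backslash G$. So $\cov_{\Delta_n''}(N_{c_2s})=e^{o(t)}$, and $R_0$ is admissible. This contradicts the choice of $Q'$, and Case 2 does not occur.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:dichotomy}}

Any orbit of a maximal unipotent subgroup is a translate of $Nx_0$. After conjugating $\La$, I may assume it is $Nx_0$.

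\begin{lem}\label{lem:factors}
Let $\La$ be as in Theorem~\ref{thm:dichotomy}. The parabolic subgroup $Q$ opposite to an exit contains no simple factor of $G$.
\end{lem}

\begin{proof}
Let $G=G_1\times G_2$ with both factors non-trivial. Covering $(N_t\cap G_2)x_0$ by balls of radius $\phi(t)$ requires at least $e^{ct}$ elements of $\La$, for large $t$. By irreducibility their projections to $G_1$ are distinct, and they have length at most $\phi(t)$. So the projection of $\La$ to a non-trivial proper factor is never discrete. By Zariski density, the identity component $G_0$ of the closure of the projection to $G_1$ is a normal subgroup. The projection to $G_1/G_0$ is discrete, so $G_0=G_1$. If $G_2\subset Q$, then a Busemann function at the exit depends only on the first factor of $X$. It is then unbounded below on $\La x_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
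If $\La$ is not cocompact, it has an exit. By Proposition~\ref{prop:parabolic} and Lemma~\ref{lem:factors}, Proposition~\ref{prop:lattice} applies to $\Delta=\La\cap Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (2) implies (1). To see that (3) implies (2), let $R\supset N$ be a minimal rational parabolic subgroup, and let $R^1$ be the common kernel of the absolute values of its rational characters. Then $N\subset R^1$, and $\La\cap R^1$ is cocompact in $R^1$ by reduction theory~\cite{Bo}.

Assume (1), and that $\La$ is not cocompact. By Theorems~\ref{thm:dichotomy} and~\ref{thm:BM}, $\La$ is a non-uniform arithmetic lattice. So $G=\mb G(\R)^\circ$ for an adjoint $\Q$-simple group $\mb G$, and $\La$ is an arithmetic subgroup of $\mb G(\Q)$.

Every proper rational parabolic subgroup $R$ is the stabilizer of an exit. Indeed, let $e$ be a rational vector spanning the top exterior power of its nilradical. Then $gx_0\mapsto\log\|g^{-1}e\|$ is a positive multiple of a Busemann function whose base point has stabilizer $R$. It is bounded below on $\La x_0$, because $\La e$ lies in a lattice.

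Take $R$ minimal, and let $Q=UL$ be opposite to this exit, so that $\dim Q=\dim R$. Proposition~\ref{prop:lattice}(1) gives a unipotent group $W\supset U$ in which $\La\cap W$ is Zariski-dense. Thus $W$ is defined over $\Q$, and lies in the unipotent radical of a minimal rational parabolic subgroup. Comparing dimensions gives $W=U$. Its normalizer $Q$ is therefore a minimal rational parabolic subgroup, and it contains $N$.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor:horosphere} and~\ref{cor:comm}}

\begin{proof}[Proof of Corollary~\ref{cor:horosphere}]
Suppose $\La$ sublinearly covers $\mathcal H$. After conjugation, $\mathcal H=N\exp(H_1^\perp)x_0$ for a unit vector $H_1$ in the closed positive chamber, where $H_1^\perp\subset\mf a$. By Theorem~\ref{thm:main}, $\La$ is a lattice. Suppose it is non-uniform, and let $H,b$ be opposite to any exit. By Lemma~\ref{lem:empty}, $b$ has a sublinear lower bound on $\mathcal H$. For $Y\in H_1^\perp$ one has $b(\exp(Y)x_0)=-\langle H,Y\rangle$, so $H=H_1$. Thus all exits have conjugate stabilizers. By the preceding proof all proper rational parabolic subgroups have the same dimension, which means that the $\Q$-rank is $1$.
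\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
Let $\La$ be the covering group. By Theorem~\ref{thm:Gr} it is a lattice. Suppose it is non-uniform, so that $\G$ is non-uniform as well. Both groups are arithmetic. Let $\mb G_\La$ and $\mb G_\G$ be the corresponding adjoint $\Q$-forms of $G$.

Choose $N$ inside a minimal $\G$-rational parabolic subgroup. For each $\g\in\G$, the orbit $\g Nx_0$ lies in a bounded neighbourhood of $\G x_0$, so $\La$ covers it sublinearly. By Theorem~\ref{thm:main}, $\g N\g^{-1}$ lies in a minimal $\La$-rational parabolic subgroup $R_\g$. A maximal unipotent subgroup lies in exactly one parabolic subgroup of each conjugacy class, so $R_\g=\g R_1\g^{-1}$.

The $\G$-orbit of $R_1$ is thus a Zariski-dense set of rational points in a flag variety of $\mb G_\La$. The action on this variety is faithful, as $\mb G_\La$ is adjoint and $\Q$-simple. For $\g\in\G$ and $\tau\in\mathrm{Aut}(\mathbb C)$, the elements $\g$ and $\tau(\g)$ agree on the orbit, so they are equal. Hence $\G\subset\mb G_\La(\Q)$. The identification of $\mb G_\G$ with $\mb G_\La$ takes a Zariski-dense set of rational points to rational points, so it is defined over $\Q$. Therefore $\G$ and $\La$ are commensurable.
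\end{proof}

\section{Linear Growth of the Injectivity Radius}\label{sec:inj}

In this section $G=\mb G(\R)^\circ$, where $\mb G$ is an adjoint $\Q$-simple group of $\Q$-rank at least $2$, and $\G\leq G\cap\mb G(\Q)$ is arithmetic. Fix a $\G$-invariant lattice of $\mf g_\Q$, whose vectors I call integral. I prove:

\begin{thm}\label{thm:algebraic}
There is $C$ such that for every $\La\leq\G$ of infinite index and every $T\geq2$ there is $g\in\G$ with $\|g\|\leq T^C$ for which $g\La g^{-1}$ has no non-trivial element of norm at most $T$.
\end{thm}

Theorem~\ref{thm:inj} follows by taking $\log T$ to be a large multiple of $r$, and $x=g^{-1}x_0$.

\paragraph{\textbf{Lattice Criterion.}}
Let $\mb P$ be a minimal rational parabolic subgroup with unipotent radical $\mb U$. Suppose a subgroup of $\G$ contains a lattice of $\mb U(\R)$ and an element of the open Bruhat cell. Its Zariski closure then contains two opposite unipotent radicals, so it is Zariski-dense. By Theorem~\ref{thm:BM} it has finite index in $\G$.

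\subsection{Notations and Terminology}

Fix $g_0\in\G$ such that $g_0\mb Pg_0^{-1}$ is opposite to $\mb P$. Roots are taken relative to a maximal $\Q$-split torus in the intersection of these two groups. The root system is irreducible. If $\theta$ is its highest root, then the centre $\mb Z$ of $\mb U$ has Lie algebra $\mf g_\theta$, and $g_0\mb Zg_0^{-1}$ has Lie algebra $\mf g_{-\theta}$. For a simple root $\alpha$, let $\mb P_\alpha\supset\mb P$ be the parabolic subgroup whose Levi factor has the single simple root $\alpha$, and let $\mb V_\alpha$ be its unipotent radical. Since the $\Q$-rank is at least $2$, the subgroup $\mb P_\alpha$ is proper.

Assume Theorem~\ref{thm:algebraic} fails. Then there are subgroups $\La_n$ of infinite index and numbers $T_n\geq2$ such that
\begin{equation}\label{eq:confined}
g\La_ng^{-1}\text{ has a non-trivial element of norm at most }T_n\text{ whenever }g\in\G,\ \|g\|\leq T_n^n.
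\end{equation}
Fix a non-principal ultrafilter. Statements about sequences are meant for almost all $n$. The ultrapower $\mathbb F$ of $\Q$ is an elementary extension of $\Q$. So $\mb G$ is $\mathbb F$-simple, with the same minimal parabolic subgroup and the same root system. Zariski closures and Lie algebras are taken over $\mathbb F$.

A sequence of numbers is \emph{moderate} if it is at most $T_n^j$ in absolute value for some fixed $j$, and \emph{negligible} if it is at most $T_n^{-j}$ for every fixed $j$. The sequences in $\G$ of moderate norm form a subgroup $\G_{\mathrm{mod}}\leq\mb G(\mathbb F)$ containing $\G$. If $v\in\G_{\mathrm{mod}}$ is unipotent and $m$ is a moderate sequence of integers, then $v^m=\exp(m\log v)$ lies in $\G_{\mathrm{mod}}$.

In the nilpotent group $\G\cap\mb U$, word length and norm are each bounded by a polynomial in the other. Put $R_n:=T_n^{\sqrt n}$. By polynomial growth there is a word ball $\Phi_n\subset\G\cap\mb U$, of radius between $R_n$ and $2R_n$, whose size increases by a factor of at most $1+C(\log R_n)/\sqrt{R_n}$ when its radius increases by $\sqrt{R_n}$. Its elements have norm at most $R_n^C$. For a sequence $E$ of subsets of $\G\cap\mb U$, put $\mu(E):=|E\cap\Phi|/|\Phi|$. Then $\mu(vE)-\mu(E)$ is negligible for every $v\in\G_{\mathrm{mod}}\cap\mb U$.

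\begin{defn}
Let $\Delta=(\Delta_n)$ be a sequence of subgroups of $\G$. A subgroup $\Theta\leq\G_{\mathrm{mod}}$ is \emph{frequent} for $\Delta$ if it is generated by a finite set $F$ for which $\mu(E_F)$ is not negligible, where
$$E_F:=\{u\in\G\cap\mb U\mid F\subset u\Delta u^{-1}\}.$$
\end{defn}

A finitely generated subgroup of a frequent group is frequent. A ball of moderate norm in $\G$ has moderate cardinality. So if every $u\Delta u^{-1}$ with $u\in\Phi$ meets a given subset of such a ball, then some element of that subset generates a frequent group.

\subsection{Recurrence and Commutators}

\begin{lem}\label{lem:recurrence}
Let $\Theta$ be frequent and $v\in\G_{\mathrm{mod}}\cap\mb U$. There is a moderate integer $m\geq1$ such that $\langle\Theta,v^m\Theta v^{-m}\rangle$ is frequent.
\end{lem}

\begin{proof}
Put $E:=E_F$ and $J:=\lceil4/\mu(E)\rceil$, a moderate integer. The sets $v^iE$, for $1\leq i\leq J$, each have measure at least $\mu(E)/2$. Their measures add up to at least $2$, so two of them intersect in measure at least $J^{-2}$. Hence $\mu(E\cap v^mE)$ is not negligible for some $1\leq m<J$. Finally, $E\cap v^mE=E_{F\cup v^mFv^{-m}}$.
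\end{proof}

In particular, for $\g\in\Theta$ one may enlarge $\Theta$ to a frequent group containing $[\g,v^m]=\g v^m\g^{-1}v^{-m}$.

\begin{lem}\label{lem:panel}
Let $\Theta$ be frequent, let $\g\in\Theta$ lie in the Bruhat cell $\mb Pw\mb P$, and let $\alpha$ be a simple root with $w^{-1}\alpha<0$. Then some frequent group containing $\Theta$ meets $\mb P_\alpha\setminus\mb P$.
\end{lem}

\begin{proof}
Write $\g=p_1wp_2$. A non-zero $Y\in\Ad(p_2^{-1})\mf g_{-w^{-1}\alpha}$ lies in $\mf u$ and satisfies $\Ad(\g)Y\in\mf p_\alpha\setminus\mf p$. The space $\{Y\in\mf u\mid\Ad(\g)Y\in\mf p_\alpha\}$ is defined by linear equations with moderate integer coefficients. By Cramer's rule it is spanned by moderate integral vectors, and one of them satisfies $\Ad(\g)Y\notin\mf p$. After multiplying $Y$ by an integer that depends only on $\G$, the element $v:=\exp Y$ lies in $\G_{\mathrm{mod}}$. For every $m\geq1$ one has $\g v^m\g^{-1}\in\mb P_\alpha\setminus\mb P$, hence $[\g,v^m]\in\mb P_\alpha\setminus\mb P$. Apply Lemma~\ref{lem:recurrence}.
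\end{proof}

\begin{lem}\label{lem:central}
If some non-trivial group is frequent for $\Delta$, then $\Delta$ contains a non-trivial element of $\G_{\mathrm{mod}}\cap\mb Z$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:panel}, some frequent group contains a non-trivial element $q$ of $\mb P$ or of one of the $\mb P_\alpha$. Let $\mb V\subset\mb U$ be the unipotent radical of this parabolic subgroup. If $q\notin\mb V$, then by Lemma~\ref{lem:centralizer} it fails to commute with some $v\in\G\cap\mb V$, and therefore with every $v^m$. Lemma~\ref{lem:recurrence} then puts $1\neq[q,v^m]\in\mb V$ in a frequent group.

In either case a frequent group contains a non-trivial $z\in\mb U$. If $z\notin\mb Z$, choose $v\in\G\cap\mb U$ not commuting with it, and replace $z$ by $[z,v^m]\neq1$. As $\mb U$ is nilpotent, this ends with $z\in\mb Z$. Now $z\in u\Delta u^{-1}$ for some $u\in\Phi$, and $z$ commutes with $u$. So $z\in\Delta$.
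\end{proof}

\subsection{Proof of Theorem~\ref{thm:algebraic}}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
I derive a contradiction from~\eqref{eq:confined} in three steps.

\paragraph{\textbf{Step 1: A frequent element of the lowest root group.}}
Choose $u_n\in\Phi_n$ so that the least norm of a non-trivial element of $\Delta_n\cap\mb Z$ is as large as possible, where
$$\Delta_n:=g_0^{-1}u_n\La_nu_n^{-1}g_0.$$
This least norm is taken to be infinite if there is no such element. For $u\in\Phi_n$ and large $n$ one has $\|ug_0^{-1}u_n\|\leq T_n^n$. So by~\eqref{eq:confined} some non-trivial group is frequent for $\Delta$, and by Lemma~\ref{lem:central} the least norm above is moderate.

By the choice of $u_n$, every group $u\La_nu^{-1}$ with $u\in\Phi_n$ contains a non-trivial element of $g_0\mb Zg_0^{-1}$ of uniformly moderate norm. Hence there is $0\neq Y\in\mf g_{-\theta}$ such that $\exp Y$ generates a group frequent for $\La=(\La_n)$. From now on `frequent' refers to $\La$.

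\paragraph{\textbf{Step 2: Zariski density.}}
Among the frequent groups containing $\exp Y$, choose $\Theta$ whose Zariski closure has the largest dimension, and let $\mf h\ni Y$ be the Lie algebra of that closure. For $v\in\G\cap\mb U$, Lemma~\ref{lem:recurrence} and maximality show that some $v^m$ normalizes $\mf h$. So $\log v$ does too, and $[\mf u,\mf h]\subset\mf h$.

Complete $Y$ to an $\mf{sl}_2$-triple $(Y',\theta^\vee,Y)$ with $Y'\in\mf g_\theta$. Then $\theta^\vee=[Y',Y]\in\mf h$. The positive eigenspaces of $\ad\theta^\vee$ lie in $[\mf u,\theta^\vee]\subset\mf h$. Applying powers of $\ad Y$ shows that the negative eigenspaces lie in $\mf h$ as well. Together they generate a non-zero ideal of $\mf g$, so $\mf h=\mf g$. In particular $\Theta$ contains an element $\g_0$ of the open Bruhat cell.

\paragraph{\textbf{Step 3: A lattice in $\mb U$.}}
Apply Lemma~\ref{lem:panel} to $\g_0$ and to each simple root in turn. After enlarging $\Theta$, it contains an element $q_\alpha\in\mb P_\alpha\setminus\mb P$ for every $\alpha$. Let $\mf w_\alpha$ be the Lie algebra of the Zariski closure of $\Theta\cap\mb V_\alpha$. Enlarge $\Theta$ again so that $\sum_\alpha\dim\mf w_\alpha$ is maximal. As in Step 2, $\mf u$ normalizes each $\mf w_\alpha$.

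Fix $\alpha$, and put $M:=\mf v_\alpha/(\mf w_\alpha+[\mf v_\alpha,\mf v_\alpha])$. For $v\in\G\cap\mb V_\alpha$, Lemma~\ref{lem:recurrence} and maximality give $[q_\alpha,v^m]\in\exp\mf w_\alpha$ for some $m\geq1$. So $q_\alpha$ fixes the image of $\log v$ in $M$. These images span $M$, and $q_\alpha$ acts trivially on $M$.

Let $\mf s_\alpha$ be the $\mathbb F$-simple algebra generated by $\mf g_\alpha$ and $\mf g_{-\alpha}$. By the Bruhat decomposition of $\mb P_\alpha$, the algebras $\mf u$ and $\Ad(q_\alpha)\mf u$ generate $\mf s_\alpha\oplus\mf v_\alpha$. Both normalize $\mf w_\alpha$, so $\mf s_\alpha\oplus\mf v_\alpha$ acts on $M$, with $\mf v_\alpha$ acting trivially. The kernel of this action contains $\Ad(q_\alpha)Z-Z$ for all $Z\in\mf u$. These vectors do not all lie in $\mf v_\alpha$, because $q_\alpha$ does not normalize $\mf u$. By simplicity, $\mf s_\alpha$ acts trivially on $M$. The coroot $\alpha^\vee\in\mf s_\alpha$ acts by a non-zero scalar on $\mf g_\beta$ for each simple root $\beta$ adjacent to $\alpha$. Therefore
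$$\mf g_\beta\subset\mf w_\alpha+[\mf u,\mf u].$$

Every simple root has a neighbour, and the simple root spaces generate $\mf u$. Consequently the logarithms of finitely many elements of $\Theta\cap\mb U$ span $\mf u/[\mf u,\mf u]$. Since $\Theta$ is frequent, for almost all $n$ some $\G$-conjugate of $\La_n$ contains the $n$-th terms of these elements and of $\g_0$. That conjugate contains a lattice of $\mb U(\R)$ and an element of the open Bruhat cell. By the lattice criterion it has finite index in $\G$, a contradiction.
\end{proof}

\end{document}
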